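\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}

\title[Target rigidity of Fano manifolds]{Target rigidity of holomorphic mappings onto Fano manifolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all deformations of a holomorphic mapping onto a Fano manifold of Picard number one, including the infinitesimal ones, come from automorphisms of the target, unless the target is a projective space. This settles a conjecture of Hwang that grew out of his work with Mok. The case left open was that of a linear variety of minimal rational tangents of positive dimension, and we show by an example that this case does occur.
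\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the deformation of holomorphic mappings onto a Fano manifold. Let $X$ be a complex projective manifold and $\varphi\colon Y\to X$ a surjective holomorphic mapping from a projective variety. The first order deformations of $\varphi$, with $Y$ and $X$ fixed, are the sections of $\varphi^*T_X$. We call $X$ {\it target rigid} if
\begin{equation}\label{rigid}
H^0(Y,\varphi^*T_X)=\varphi^*H^0(X,T_X)
\end{equation}
for all such $Y$ and $\varphi$. A section of $\varphi^*T_X$ can be viewed as a multivalued holomorphic vector field on $X$, and \eqref{rigid} says that every such field is single valued. It implies that every deformation of $\varphi$ is obtained by composing $\varphi$ with automorphisms of $X$. The notions used in this introduction are explained in Section \ref{prelim}.

Deformations of surjective mappings have been studied for many classes of targets, see e.g.\ \cite{HM01}, \cite{HM03}, \cite{HM04}, \cite{HKP06}, \cite{Hw07}, \cite{KP08}, \cite{Hw09}. When the target is not uniruled, they are described in \cite{HKP06}. We consider the opposite situation, in which $X$ is a Fano manifold of Picard number one. Projective space is not target rigid, and it was conjectured that it is the only exception (see \cite{Hw07}, \cite{Hw09}).

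The known results depend on the variety of minimal rational tangents $\cC_x\subset\bP(T_xX)$ at a general point $x$. Hwang and Mok \cite{HM04} showed that deformations come from automorphisms if $\cC_x$ is not a finite union of linear subspaces, or if it is a finite set. Hwang \cite{Hw09} proved \eqref{rigid} in the same two cases. This leaves the case where $\cC_x$ is a union of linear subspaces of positive dimension. There, rigidity of deformations was proved in \cite{Hw07} under the extra hypothesis that any two surfaces in $X$ have proportional classes in $H_4(X,\C)$. As far as we know, the problem has remained open without this hypothesis. We prove the conjecture in full.

\begin{theorem}\label{main}
Let $X$ be a Fano manifold of Picard number one that is not a projective space. Then $X$ is target rigid.
\end{theorem}

It has been expected that projective space is the only Fano manifold of Picard number one for which $\cC_x$ is linear of positive dimension, which would have made the remaining case empty. This is not so. The variety of lines on a general cubic sevenfold is a Fano manifold with $b_2=1$ and $b_4=2$ whose $\cC_x$ is a finite union of lines (Proposition \ref{cubic}). The example is elementary and may have been noticed before.

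None of the hypotheses in Theorem \ref{main} can be dropped.

\begin{example}
The endomorphisms of $\bP^n$ given by quadratic forms depend on more parameters than $\Aut(\bP^n)$, so $\bP^n$ is not target rigid. Taking products, we see that neither is $\bP^1\times\bP^1$. Finally, let $X$ be the symmetric square of $\bP^2$, a singular Fano variety of Picard number one, and let $\varphi\colon\bP^2\times\bP^2\to X$ be the quotient map. For $g\in\Aut(\bP^2)$, the mapping $(x,y)\mapsto\varphi(gx,y)$ is a deformation of $\varphi$. If $g\neq1$, it is not symmetric in $x$ and $y$, so it does not come from an automorphism of $X$.
\end{example}

Theorem \ref{main} determines the space of surjective mappings onto $X$ as a scheme.

\begin{theorem}\label{hom}
Let $X$ be as in Theorem $\ref{main}$, and let $\varphi\colon Y\to X$ be a surjective holomorphic mapping from a projective variety. Then $g\mapsto g\circ\varphi$ is an isomorphism of $\Aut^0(X)$ onto the connected component of $\Hom(Y,X)$ that contains $\varphi$. In particular, the deformations of $\varphi$ are unobstructed.
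\end{theorem}

It also shows that group actions on the source always descend.

\begin{theorem}\label{equiv}
Let $\varphi\colon Y\to X$ be as in Theorem $\ref{hom}$. If a connected algebraic group acts on $Y$, then it acts on $X$, in a unique way, so that $\varphi$ is equivariant. In particular, if $Y$ is almost homogeneous, or spherical, then so is $X$.
\end{theorem}

Our starting point is an argument of Ebenfelt and Son \cite{ES12} in CR geometry. They consider a determinant on a manifold with two fibrations, the complexification of a real submanifold. Using Cramer's rule and unique factorization, they show by one identity that its zero set is a union of fibers of the first fibration, and by another that it is a union of fibers of the second. Since chains of fibers fill an open set, the determinant cannot vanish.

We use no result of \cite{ES12}, but we use this scheme. When $\cC_x$ is linear, a Galois cover of $X$ carries several fibrations, and Picard number one replaces the condition on chains (Lemma \ref{chains}). The argument by two identities appears in Lemma \ref{independent}, where it shows that a determinant of multivalued vector fields is not identically zero. This forces the flows of these fields to be translations along minimal rational curves. Three such flows lie in one plane, and their combinations produce a rational curve whose degree is strictly between the minimal degree and twice the minimal degree. Bend and break then gives a contradiction. The preparatory Lemmas \ref{chains}--\ref{local} go back, in one form or another, to the study of webs in \cite{HM03}, \cite{HM04}, \cite{Hw07}, \cite{Hw09}; we include their proofs.

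Section \ref{prelim} collects the results that we quote and reduces Theorem \ref{main} to a statement on Galois covers. The proofs are in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

We work over $\C$, and varieties are reduced and irreducible. Throughout, $X$ is a Fano manifold of dimension $n$ and Picard number one. Thus $X$ is simply connected, and every nonzero effective divisor on $X$ is ample.

For a nonconstant morphism $\gamma\colon\bP^1\to X$, we put $\deg\gamma=\deg\gamma^*K_X^{-1}$. We call $\gamma$ {\it free} if $\gamma^*T_X$ is globally generated. We use the following standard facts (see \cite[Section II.3]{Ko96}).
\begin{itemize}
\item If the image of $\gamma$ contains a very general point of $X$, then $\gamma$ is free.
\item If $\gamma$ is free, then $\Hom(\bP^1,X)$ is smooth at $\gamma$, and the evaluation map to $X$ is smooth along $\bP^1\times\{\gamma\}$. Hence a general deformation of $\gamma$ avoids any given closed set of codimension two and is transversal to any given reduced divisor.
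\end{itemize}
Let $\delta$ be the least degree of a free morphism. Then every rational curve through a very general point has degree at least $\delta$.

Let $\cK$ be an irreducible component of the space of rational curves on $X$ that contains a free curve of degree $\delta$. For general $x\in X$, the {\it variety of minimal rational tangents} $\cC_x\subset\bP(T_xX)$ is the closure of the set of tangent directions at $x$ of the members of $\cK$ through $x$. It has pure dimension $\delta-2$. We say that it is {\it linear} if it is a finite union of linear subspaces. We quote two results. The first rests on the Cartan--Fubini extension theorem of \cite{HM01}, \cite{HM04}.

\begin{theorem}[Hwang \cite{Hw09}]\label{nonlinear}
If $\cC_x$ is not linear for general $x$, then $X$ is target rigid.
\end{theorem}

\begin{proposition}[{Araujo \cite[Theorem 3.1]{Ar06}, Hwang \cite[Section 2]{Hw07}}]\label{structure}
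Suppose that $\cC_x$ is linear for general $x$, and put $k=\delta-1$. Then there are smooth varieties $\cU$, $B$ and morphisms $\rho\colon\cU\to B$, $\mu\colon\cU\to X$ with the following properties.
\begin{enumerate}
\item[(i)] $\rho$ is smooth and projective, with fibers isomorphic to $\bP^k$.
\item[(ii)] $\mu$ is \'etale.
\item[(iii)] For general $x\in X$, the subspaces $d\mu(\ker d\rho_p)\subset T_xX$, $p\in\mu^{-1}(x)$, are distinct.
\end{enumerate}
\end{proposition}

Here $\cU$ is an open subset of the Stein factorization of the evaluation map of $\cK$, and the members of $\cK$ lift to lines in the fibers of $\rho$. Since $K_\cU-\mu^*K_X$ has degree zero on these lines, (ii) holds after shrinking $B$. The subspaces in (iii) give the components of $\cC_x$, and they are distinct because the tangent map is birational \cite{HM04}.

By Theorem \ref{nonlinear}, we may assume from now on that we are in the situation of Proposition \ref{structure}. If $k=n$, then $\mu\colon\bP^n\to X$ is an isomorphism. Hence we also assume that $1\le k<n$, so that $\dim B>0$.

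Let $L$ be a finite Galois extension of $\C(X)$ that contains $\C(\cU)$, with Galois group $G$. Let $f\colon Z\to X$ be the normalization of $X$ in $L$, and put
\[
V=H^0(Z,f^*T_X).
\]
Then $G$ acts on $V$, and $V^G=f^*H^0(X,T_X)$. Given $\varphi\colon Y\to X$, we can replace $Y$ by its normalization, then by the Stein factorization, and then by a cover $Z$ as above. These steps can only enlarge the left side of \eqref{rigid}. Thus, {\it to prove Theorem $\ref{main}$ it suffices to show that $G$ acts trivially on $V$, for every choice of $L$.}

An element $v\in V$ has a value $v(z)\in T_{f(z)}X$ at every $z\in Z$. It is also a rational vector field on $Z$, that is, an element of $\Der(L)$, and as such it may have poles along the ramification divisor.

By Zariski's main theorem, $\cU$ is open in the normalization $\overline\cU$ of $X$ in $\C(\cU)$. Let $d$ be the degree of $\mu$. The $d$ embeddings of $\C(\cU)$ into $L$ over $\C(X)$ give finite morphisms $q_j\colon Z\to\overline\cU$. We put $Z_j=q_j^{-1}(\cU)$ and consider the proper morphisms
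\[
\rho_j=\rho\circ q_j\colon Z_j\to B,\qquad j=1,\dots,d.
\]
Let $F_j\subset\Der(L)$ be the annihilator of $\rho_j^*\C(B)$. It is an $L$-subspace of dimension $k$, and it defines a foliation $\cF_j$ on $Z$. By a {\it leaf} of $\cF_j$ we mean a connected component of a fiber of $\rho_j$. The $F_j$ are distinct by (iii). The group $G$ permutes them transitively, and $gF_j=F_j$ if and only if $q_j\circ g=q_j$. We put
\[
V_j=V\cap F_j .
\]
The spaces $V_j$ all have the same dimension, which we denote by $r$.

Let $E\subset Z$ be a prime divisor. At a general point of $E$, the variety $Z$ is smooth and $\cF_j$ is a subbundle of $T_Z$. We say that $E$ is {\it tangent} to $\cF_j$ if $\cF_j\subset T_E$ at such a point, and {\it transversal} to $\cF_j$ otherwise. Then
\begin{equation}\label{meets}
E\text{ is transversal to }\cF_j\iff E\text{ meets a general fiber of }\rho_j .
\end{equation}
Indeed, if $E$ is transversal, the local leaves through points of $E$ fill an open set. A general one lies in a fiber of $\rho_j$, because these fibers are compact. The converse follows from generic smoothness of $\rho_j|_E$. Applying the Stein factorization to $\rho_j$, we see that a transversal divisor meets every leaf of $\cF_j$.

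We write $I_E\subset G$ for the inertia group of $E$, that is, the cyclic group of elements fixing $E$ pointwise. We call $E$ a {\it ramification divisor} if $I_E\ne1$. Since $X$ is smooth and simply connected, purity of the branch locus shows that the groups $I_E$ generate $G$.

\section{Proof of the main theorem and corollaries}\label{proofs}

We keep the notation of Section \ref{prelim}. The first lemma plays the part that finite type plays in \cite{ES12}.

\begin{lemma}\label{chains}
No prime divisor of $Z$ is tangent to all the $\cF_j$. An element of $L$ that is annihilated by all the $F_j$ is constant. Moreover, $d\ge2$.
\end{lemma}

\begin{proof}
Let $E$ be a prime divisor. The ample divisor $f(E)$ meets the image of every fiber of $\rho$. Hence some translate $gE$ meets a general fiber of $\rho_1$, and $E$ is transversal to $g^{-1}\cF_1$ by \eqref{meets}. If a nonconstant function were annihilated by all the $F_j$, the components of a general level set would be tangent to all the $\cF_j$. Finally, $F_1$ annihilates nonconstant functions because $\dim B>0$, so $d\geq2$.
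\end{proof}

Since $\mu$ is \'etale, we have $f^*T_X=q_j^*T_\cU$ on $Z_j$. Hence each $v\in V$ has a {\it normal component} $d\rho(v)\in H^0(Z_j,\rho_j^*T_B)$, which vanishes if and only if $v\in V_j$. The normal component is constant on each leaf of $\cF_j$, because leaves are compact and connected.

\begin{lemma}\label{web}
We have $[V,F_j]\subset F_j$ for all $j$, and $F_i\cap F_j=0$ for $i\neq j$.
\end{lemma}

\begin{proof}
Let $v\in V$, $\xi\in F_j$ and $a\in\rho_j^*\C(B)$. The function $v(a)$ is constant on the general leaves of $\cF_j$, so $[v,\xi](a)=v(\xi a)-\xi(va)=0$. Thus $[v,\xi]\in F_j$.

Suppose that $F_i\cap F_j\neq0$. Then the fibers of $\rho_i$ and $\rho_j$ through a general point $z$ contain a common complete curve through $z$. On its normalization, consider the composite
\[
q_i^*T_{\cU/B}\to f^*T_X\to\rho_j^*T_B .
\]
The first bundle is ample, being a finite pull-back of $T_{\bP^k}$, and the last is trivial. So the composite is zero, and $\cF_i=\cF_j$ at $z$. Since $z$ is general, $i=j$.
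\end{proof}

\begin{lemma}\label{local}
Let $E\subset Z$ be a prime divisor.
\begin{enumerate}
\item[(a)] If $E$ is transversal to $\cF_j$ and $g\in I_E$, then $gF_j=F_j$ and $(g-1)V\subset V_j$.
\item[(b)] If $E$ is tangent to $\cF_j$, then every $v\in V_j$, as a vector field on $Z$, is regular and tangent to $E$ at a general point of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Near a point of $E\cap Z_j$, the maps $q_j$ and $q_j\circ g$ are lifts of $f$ through the \'etale map $\mu$, and they agree at that point. Hence they are equal, and $gF_j=F_j$. For $v\in V$, the section $gv-v$ of $f^*T_X$ vanishes on $E$. Every leaf of $\cF_j$ meets $E$, so the normal component of $gv-v$ is zero.

(b) Near a general point of $E$, choose coordinates $(s,y_2,\dots,y_n)$ on $Z$, and coordinates on $X$, in which $E=\{s=0\}$ and
\begin{equation}\label{normalform}
f(s,y)=(s^e,y).
\end{equation}
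The forms $dy_\alpha$ generate the dual of $\cF_j$, and $ds$ vanishes on $\cF_j$ along $E$. So there are holomorphic functions $c_\alpha$ with $\xi(s)=s\sum c_\alpha\,\xi(y_\alpha)$ for all $\xi\in F_j$. If $v\in V_j$, then the $v(y_\alpha)$ are holomorphic, and therefore so is $v(s)/s$.
\end{proof}

{\it From here until the end of the proof of Theorem $\ref{main}$, we suppose that $G$ acts nontrivially on $V$.} Then some inertia group acts nontrivially, so $r\ge1$ by Lemmas \ref{chains} and \ref{local}(a). Let $G_0$ be the kernel of the action. It preserves each $V_j\neq0$, hence each $F_j$ by Lemma \ref{web}, and hence each $q_j$. We may therefore replace $Z$ by $Z/G_0$, which does not change $V$. Thus we assume that $G$ acts faithfully on $V$.

We put $W=V_1+\dots+V_d$, and we let $D\subset X$ be the reduced branch divisor of $f$. It is not empty, and $f^{-1}(D)$ is the union of the ramification divisors.

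\begin{lemma}\label{mirrors}
Let $E$ be a ramification divisor and $g$ a generator of $I_E$.
\begin{enumerate}
\item[(a)] $E$ is transversal to exactly one foliation $\cF_j$. We call $j$ the {\it type} of $E$.
\item[(b)] There are indices $i,l$, with $i,j,l$ distinct, such that $gF_i=F_l$ and $g-1$ maps $V_i$ isomorphically onto $V_j$. In particular, $(g-1)W=V_j$, and all elements of $V_j$ vanish on $E$ as sections of $f^*T_X$.
\item[(c)] The elements of $W$ are commuting regular vector fields on $Z$, tangent to all the ramification divisors.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(g-1)V\neq0$, part (a) follows from Lemmas \ref{chains}, \ref{web} and \ref{local}(a).

Suppose first that $gF_i=F_l$ for some $i\ne l$. Then $i,l\neq j$, because $gF_j=F_j$. As $V_i\cap V_l=0$, the map $g-1\colon V_i\to V_j$ is injective, hence bijective. This gives (b) for such $g$, and it shows that $V_j\subset V_i+V_l$. At least one ramification divisor has a generator of this kind, because the inertia groups generate $G$ and $G$ is transitive on $d\ge2$ foliations. By transitivity,
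\begin{equation}\label{sum}
V_j\subset\sum_{i\neq j}V_i\qquad\text{for every }j.
\end{equation}

Now suppose that $g$ fixes every $F_i$. For $i\neq j$, we have $(g-1)V_i\subset V_i\cap V_j=0$. By \eqref{sum}, $g$ acts trivially on $V_j$, so $(g-1)^2=0$ on $V$. As $g$ has finite order, it acts trivially on $V$, which is impossible. This proves (b).

For $i\neq j$, Lemma \ref{web} gives $[V_i,V_j]\subset F_i\cap F_j=0$. By \eqref{sum}, also $[V_j,V_j]=0$. If $E$ has type $j$, then $W=\sum_{i\ne j}V_i$ by \eqref{sum}, so all elements of $W$ are regular and tangent to $E$ at its general point, by Lemma \ref{local}(b). They are clearly regular where $f$ is \'etale. Since $Z$ is normal, they are derivations of $\cO_Z$.
\end{proof}

By (c), the space $W$ integrates to a commutative group of automorphisms $\exp(w)$ of $Z$, which preserve $f^{-1}(D)$. By (b), we may number the foliations and fix $g\in G$ so that
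\begin{equation}\label{triple}
gF_2=F_3,\qquad g-1\colon V_2\to V_1\ \text{ is an isomorphism.}
\end{equation}
The next lemma is the argument by two identities mentioned in the introduction.

\begin{lemma}\label{independent}
A $\C$-basis of $V_j$ is linearly independent over $L$.
\end{lemma}

\begin{proof}
We may take $j=1$. If the claim fails, there are $\C$-independent elements $u_0,\dots,u_m\in V_1$ such that $u_1,\dots,u_m$ are independent over $L$ and
\begin{equation}\label{first}
u_0=\sum_{\alpha=1}^ma_\alpha u_\alpha .
\end{equation}
Here the $a_\alpha\in L$ are the ratios of minors given by Cramer's rule. Let $\xi\in F_i$ with $i\neq1$. Taking the bracket of \eqref{first} with $\xi$ and using Lemma \ref{web}, we get
\[
\sum\xi(a_\alpha)u_\alpha=[\xi,u_0]-\sum a_\alpha[\xi,u_\alpha]\in F_1\cap F_i=0 .
\]
So the $a_\alpha$ are annihilated by $F_2,\dots,F_d$.

To reach $F_1$, write $u_\alpha=gv_\alpha-v_\alpha$ with $v_\alpha\in V_2$, as in \eqref{triple}. Then \eqref{first} becomes
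\[
v_0-\sum a_\alpha v_\alpha=gv_0-\sum a_\alpha\,(gv_\alpha).
\]
The left side lies in $F_2$ and the right side in $F_3$. Hence both vanish, and we obtain a second identity with the same coefficients:
\begin{equation}\label{second}
v_0=\sum_{\alpha=1}^ma_\alpha v_\alpha .
\end{equation}
The fields $v_1,\dots,v_m$ are independent over $L$. Indeed, $\sum c_\alpha v_\alpha=0$ implies that $\sum c_\alpha u_\alpha=\sum c_\alpha\,(gv_\alpha)$ lies in $F_1\cap F_3=0$. Taking the bracket of \eqref{second} with $\xi\in F_1$, we find as before that $\xi(a_\alpha)=0$.

By Lemma \ref{chains}, the $a_\alpha$ are constant. This contradicts the choice of $u_0,\dots,u_m$.
\end{proof}

We now attach a vector bundle to $W$. Let $X_0\subset X$ be the complement of a closed set of codimension at least two, chosen so that over $X_0$ the variety $Z$ and the divisor $D$ are smooth, and $f$ has the local form \eqref{normalform}. The sheaf
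\[
\cE=(f_*\cO_Z\otimes W^*)^G
\]
is locally free on $X_0$. Let $\cA$ be the line bundle on $X$ that extends $\det\cE^*|_{X_0}$.

A $1$-form $\omega$ on $X$ defines the section $w\mapsto\omega(w)$ of $\cE$. By Lemma \ref{mirrors}(c), this remains true if $\omega$ has logarithmic poles along $D$. Dualizing, we get a homomorphism
\begin{equation}\label{iota}
\iota\colon\cE^*\to T_X(-\log D)\qquad\text{on }X_0 .
\end{equation}
Away from $D$, its pull-back to $Z$ is the evaluation map $W\otimes\cO_Z\to f^*T_X$.

We call $\gamma\colon\bP^1\to X$ {\it good} if it is nonconstant, takes values in $X_0$, is transversal to $D$, and passes through a general point of $X$. A general deformation of a free morphism is good. For good $\gamma$, let $\Gamma$ be a connected component of the smooth curve $\bP^1\times_XZ$, and let $H\subset G$ be its stabilizer. Let $J$ be the set of types of the ramification divisors met by $\Gamma$. It is not empty, since $D$ is ample.

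\begin{lemma}\label{splitting}
Let $\gamma$ be good, and put $M=\sum_{j\in J}V_j$. Then $\gamma^*\cE^*$ is the direct sum of a trivial bundle and a bundle
\[
\cO(a_1)\oplus\dots\oplus\cO(a_{\dim M}),\qquad a_i\ge1 .
\]
If $J=\{j\}$, then $\iota$ is injective on the second summand as a map of sheaves. After pull-back to $\Gamma$, its image is generically the subspace spanned by $V_j$.
\end{lemma}

\begin{proof}
The Galois cover $\pi\colon\Gamma\to\bP^1$ has group $H$. This group is generated by the inertia groups of the ramification divisors met by $\Gamma$, because $\bP^1$ is simply connected and $\gamma$ is transversal to $D$. By Lemma \ref{mirrors}(b), $M=\sum_{h\in H}(h-1)W$. Thus $W=W^H\oplus M$ and $(M^*)^H=0$. Since taking invariants commutes with base change,
\[
\gamma^*\cE=(\pi_*\cO_\Gamma\otimes W^*)^H=\big(\cO\otimes(W^H)^*\big)\oplus(\pi_*\cO_\Gamma\otimes M^*)^H .
\]
The last summand has rank $\dim M$ and no nonzero sections, so it is a sum of line bundles of negative degree. The final assertions follow from Lemma \ref{independent}.
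\end{proof}

\begin{lemma}\label{lines}
The following hold.
\begin{enumerate}
\item[(a)] $\deg\gamma^*\cA=r\deg\gamma/\delta$ for every nonconstant $\gamma\colon\bP^1\to X$.
\item[(b)] Let $z\in Z$ be general and $0\neq u\in V_j$. Then $t\mapsto q_j(\exp(tu)z)$ extends to an isomorphism of $\bP^1$ onto a line in a fiber of $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $j=1$. Let $P\cong\bP^k$ be a general fiber of $\rho$, and put $D_P=P\cap\mu^{-1}(D)$. By \eqref{meets}, the ramification divisors that meet $q_1^{-1}(P)$ all have type $1$.

(a) Let $C\subset P$ be a general line. Then $\mu|_C$ is good and has degree $k+1=\delta$. Choosing $\Gamma$ inside $q_1^{-1}(C)$, we have $J=\{1\}$. Lemma \ref{splitting} gives an injection
\[
\cO(a_1)\oplus\dots\oplus\cO(a_r)\to T_P|_C=\cO(2)\oplus\cO(1)^{k-1}.
\]
A summand with $a_i\geq2$ would be mapped isomorphically onto $T_C$. This is impossible: $C$ meets $D_P$ transversally, while the image of $\iota$ is tangent to $D$ by \eqref{iota}. Hence all $a_i=1$, and $\cA$ has degree $r$ on $C$. Since $X$ has Picard number one, (a) follows.

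(b) We first show that $V_1$ spans a foliation of $P$ with linear leaves. (The argument is the classical one for foliations of degree zero.) Let $G_1$ be the stabilizer of $F_1$, and consider the sheaf
\[
\cE_1=\big((q_1)_*\cO_{Z_1}\otimes V_1^*\big)^{G_1}
\]
on $\cU$. On $P$, outside a set of codimension two, it is locally free of rank $r$. There, as in \eqref{iota}, we have a generically injective map $\cE_1^*\to T_P(-\log D_P)$. By the proof of (a), $\cE_1^*|_C\cong\cO(1)^r$. Taking determinants, we get a nonzero section
\[
\theta\in H^0\Big(P,\textstyle\bigwedge^rT_P\otimes\cO(-r)\Big)=\textstyle\bigwedge^r\C^{k+1}.
\]
Its value at $[x]\in P$ is the class of $\theta$ modulo $x$. If $u_1,\dots,u_r$ is a basis of $V_1$, then over $P\setminus D_P$ the pull-back of $\theta$ is a nowhere vanishing multiple of $u_1\wedge\dots\wedge u_r$.

The fields $u_\alpha$ commute, so $\theta$ defines a regular foliation of rank $r$ on $\{\theta\neq0\}$. This foliation is tangent to $D_P$, so $D_P\cap\{\theta\ne0\}$ is a union of its leaves. The line through $[x]$ and $[y]$ is tangent to the foliation at $[x]$ if and only if $\theta\wedge x\wedge y=0$. This condition depends only on the line. Hence the leaf through a general point of $P$ contains, locally, every line tangent to it at that point. It is therefore open in a linear subspace $\Lambda\cong\bP^r$.

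The restriction of $\theta$ to $\Lambda$ is a nonzero section of $\bigwedge^rT_\Lambda\otimes\cO(-r)=\cO(1)$. So it vanishes exactly on a hyperplane $\Lambda_\infty$, and the leaf is $\Lambda\setminus\Lambda_\infty$. This leaf is not contained in $D_P$, hence it is disjoint from $D_P$. As $D_P\cap\Lambda$ is a nonempty hypersurface in $\Lambda$, it equals $\Lambda_\infty$.

It follows that $q_1$ is an unramified cover over $\Lambda\setminus\Lambda_\infty\cong\C^r$, and so has a section through any given point above it. This section extends to $\Lambda\to Z$, because $q_1$ is finite. Restricting $u$ along it, we get a holomorphic vector field on $\Lambda$. This field vanishes on $\Lambda_\infty$, since $\Lambda_\infty$ is mapped into ramification divisors of type $1$ (Lemma \ref{mirrors}(b)). In affine coordinates $\zeta$ on $\Lambda\setminus\Lambda_\infty$, it therefore has the form $\lambda\zeta+c$, with $\lambda\in\C$ and $c\in\C^r$. It has no zero in $\C^r$, because $u_1\wedge\dots\wedge u_r$ has none. Hence $\lambda=0$ and $c\neq0$. The flow of $u$ is thus a translation, which proves (b).
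\end{proof}

\begin{lemma}\label{intermediate}
There is a free morphism $\gamma\colon\bP^1\to X$ with $\delta<\deg\gamma\le\frac32\delta$.
\end{lemma}

\begin{proof}
Take $0\neq v\in V_2$ and put $u=gv-v$. By \eqref{triple},
\[
u\in V_1,\qquad v\in V_2,\qquad u+v\in V_3 .
\]
These three vectors span a plane $\Pi\subset W$ and are pairwise independent.

Choose $N$ so that $ND$ is very ample, and let $m$ be the degree of $ND$ on the lines in the fibers of $\rho$. We regard the elements of $R=H^0(X,\cO(ND))$ as regular functions on $X\setminus D$. The flows preserve $f^{-1}(X\setminus D)$. So Lemma \ref{lines}(b) shows that every $\psi\in R$ is a polynomial of degree at most $m$ along a general orbit of any $w\in V_j$. In other words, $w^{m+1}(\psi\circ f)=0$ identically.

Fix a very general point $z\in Z$ and put
\[
p_\psi(w)=\psi\big(f(\exp(w)z)\big),\qquad w\in\Pi,\ \psi\in R .
\]
The entire function $p_\psi$ is annihilated by $\partial_u^{m+1}$, $\partial_v^{m+1}$ and $\partial_{u+v}^{m+1}$. In particular, it is a polynomial. Let $\Delta$ be the maximum of the degrees of the $p_\psi$. We claim that
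\begin{equation}\label{bounds}
m<\Delta\le\tfrac32m .
\end{equation}

Suppose that $\Delta\le m$. Then, for each $\psi$, the coefficient of $t^m$ in $p_\psi(tu+\beta v)$ does not depend on $\beta\in\C$. These coefficients are not all zero, because $t\mapsto f(\exp(tu)z)$ has degree $m$ with respect to $ND$. Hence they are the homogeneous coordinates of the point
\[
\lim_{t\to\infty}f\big(\exp(tu+\beta v)z\big)=f\big(\exp(\beta v)z_\infty\big),\qquad z_\infty=\lim_{t\to\infty}\exp(tu)z .
\]
So this point does not depend on $\beta$, and $v(z_\infty)=0$ in $T_{f(z_\infty)}X$. But $z_\infty$ lies on the leaf of $\cF_1$ through $z$. On that leaf the normal component of $v$ is constant, and it is nonzero because $v\notin F_1$ and $z$ is general. This contradiction proves that $\Delta>m$.

Next, choose $\psi$ with $\deg p_\psi=\Delta$. The leading form of $p_\psi$ is also annihilated by the three operators above. So it vanishes to order at least $\Delta-m$ at each of the three points $[u]$, $[v]$, $[u+v]$ of $\bP(\Pi)$. Thus $3(\Delta-m)\le\Delta$, which completes the proof of \eqref{bounds}.

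For general $w\in\Pi$, put $\gamma(t)=f(\exp(tw)z)$. In the embedding defined by $R$, this curve is given by the polynomials $p_\psi(tw)$. They have maximal degree $\Delta$, and they have no common zero since $1\in R$. So $\gamma$ extends to a morphism $\bP^1\to X$ of degree $\Delta$ with respect to $ND$, and $\deg\gamma=\delta\Delta/m$. It is free because it passes through the very general point $f(z)$.
\end{proof}

We can now prove the main result. The next step uses the smoothness of $X$ once more, to move the curve just constructed into general position.

\begin{proof}[Proof of Theorem $\ref{main}$]
By Section \ref{prelim}, it suffices to derive a contradiction from our assumption that $G$ acts nontrivially on $V$. Let $\gamma$ be a very general deformation of the morphism in Lemma \ref{intermediate}. It is good, and by Lemma \ref{lines}(a),
\[
r<\deg\gamma^*\cA<2r .
\]
In the notation of Lemma \ref{splitting}, $\dim M\le\sum a_i=\deg\gamma^*\cA<2r$. Two distinct spaces $V_i$, $V_j$ span a space of dimension $2r$. Hence $J$ consists of a single index $j$, and $\dim M=r$. Since $a_1+\dots+a_r>r$, some $a_i$ is at least $2$. Therefore $\iota$ gives a nonzero homomorphism
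\[
\sigma\colon\cO(2)\to\gamma^*T_X
\]
whose pull-back to $\Gamma$ takes values in $\cF_j$.

We claim that $\sigma$ is not proportional to the differential $d\gamma\colon T_{\bP^1}\to\gamma^*T_X$. If it were, $\Gamma$ would be tangent to $\cF_j$. As it passes through a general point, it would be mapped into a fiber of $\rho_j$. The group $H$ is generated by inertia groups of divisors of type $j$, so it preserves $q_j$ by Lemma \ref{local}(a). Hence $\gamma$ would factor through a fiber $\bP^k$ of $\rho$, and $\deg\gamma$ would be a multiple of $\delta$. This is excluded by Lemma \ref{intermediate}, and the claim follows.

Thus $h^0(\bP^1,\gamma^*T_X\otimes\cO(-2))\ge2$, while $\deg\gamma<2\delta$. This contradicts the following lemma and finishes the proof.
\end{proof}

The lemma is a standard form of Mori's bend and break (cf.\ \cite{Mo79}, \cite[Section II.5]{Ko96}). We give the proof because we need the two fixed points to end up on different components.

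\begin{lemma}\label{break}
Let $\gamma$ be a very general deformation of a free morphism of degree less than $2\delta$. Then $h^0(\bP^1,\gamma^*T_X\otimes\cO(-2))\le1$.
\end{lemma}

\begin{proof}
The points $x=\gamma(0)$ and $y=\gamma(\infty)$ are distinct, and each is very general in $X$. So every rational curve through $x$ or $y$ has degree at least $\delta$. In particular, $\gamma$ is birational onto its image.

By generic smoothness, the space of morphisms with $0\mapsto x$ and $\infty\mapsto y$ has dimension $h^0(\gamma^*T_X\otimes\cO(-2))$ at $\gamma$. Suppose that this is at least $2$. The reparametrizations of $\gamma$ account for only one dimension, so there is a one-parameter family of such morphisms whose images move. Completing the family, we get a smooth projective surface $S$, a fibration $S\to T$ over a curve with general fiber $\bP^1$, and a generically finite morphism $e\colon S\to X$. There are two sections $S_x$, $S_y$, which $e$ contracts to $x$ and $y$.

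Each fiber is a tree of smooth rational curves of total degree less than $2\delta$. Its image is connected and contains $x$ and $y$. Hence it has exactly one component $\Phi$ that is not contracted by $e$ and whose image contains $x$ or $y$, and $\Phi$ has multiplicity one.

If $S_x$ does not meet $\Phi$, consider the connected piece of the rest of the fiber that $S_x$ does meet. This piece is contracted to $x$. Otherwise, a noncontracted component of it nearest to $S_x$ would pass through $x$. The same holds for $S_y$ and $y$.

In each fiber, blow down all components other than $\Phi$. This is possible because $\Phi$ has multiplicity one, and it yields a $\bP^1$-bundle over $T$. By the preceding paragraph, the images $S_x'$, $S_y'$ of the two sections are disjoint, and their total transforms in $S$ are contracted by $e$. The Hodge index theorem then gives $(S_x')^2<0$ and $(S_y')^2<0$. But disjoint sections of a $\bP^1$-bundle satisfy $(S_x')^2+(S_y')^2=(S_x'-S_y')^2=0$, a contradiction.
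\end{proof}

We turn to the corollaries.

\begin{proof}[Proof of Theorem $\ref{hom}$]
The orbit map $g\mapsto g\circ\varphi$ is injective because $\varphi$ is surjective. By Theorem \ref{main}, applied to each $g\circ\varphi$, its differential is everywhere bijective. As $\Aut^0(X)$ is smooth, the orbit map is an open immersion into $\Hom(Y,X)$.

Surjectivity is preserved under deformation, since it is equivalent to the positivity of $(\varphi^*K_X^{-1})^n\cdot\mathcal L^{\dim Y-n}$ for an ample line bundle $\mathcal L$ on $Y$. So the connected component of $\varphi$ is a disjoint union of open orbits, and hence it is a single orbit.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{equiv}$]
Let $\mathbf G$ be the group. The morphism $\mathbf G\to\Hom(Y,X)$, $h\mapsto\varphi\circ h$, takes values in the connected component of $\varphi$. By Theorem \ref{hom}, there is a unique morphism $\chi\colon\mathbf G\to\Aut^0(X)$ with $\varphi\circ h=\chi(h)\circ\varphi$. It is a homomorphism because $\varphi$ is surjective. If $\mathbf G$, or a Borel subgroup of it, has a dense orbit in $Y$, then the image of that orbit is a dense orbit in $X$.
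\end{proof}

It remains to show that the case treated in this section is not empty.

\begin{proposition}\label{cubic}
Let $X$ be the variety of lines on a general cubic hypersurface $Q\subset\bP^8$. Then $X$ is a Fano manifold of dimension $10$ with $b_2(X)=1$ and $b_4(X)=2$. Its variety of minimal rational tangents at a general point is a finite union of lines.
\end{proposition}

\begin{proof}
In the Grassmannian $\mathrm{Gr}(2,9)$, the variety $X$ is the zero locus of a general section of the third symmetric power of the dual tautological bundle. So it is smooth of dimension $14-4=10$, and adjunction gives $K_X^{-1}=\cO(9-6)=\cO(3)$ in the Pl\"ucker embedding. The Lefschetz theorem of Debarre and Manivel \cite[Section 3]{DM98} shows that, for these degrees and dimensions, $H^i(\mathrm{Gr}(2,9),\mathbb Q)\to H^i(X,\mathbb Q)$ is bijective for $i<5$. This gives the Betti numbers.

A line in $X$ through the point $[\ell]$ is the pencil of lines through a point of $\ell$ in a plane $\Sigma$ with $\ell\subset\Sigma\subset Q$. The planes of $\bP^8$ containing $\ell$ form a $\bP^6$. Those contained in $Q$ are cut out by six equations, of degrees $1,1,1,2,2,3$, so at least one exists. Hence $X$ is covered by lines, and $\delta=3$.

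For general $\ell$, the lines of $X$ through $[\ell]$ are free, so they form a family of dimension $\delta-2=1$. Each $\Sigma$ already contributes a one-dimensional family, namely the lines through $[\ell]$ in the dual plane $\Sigma^*\subset X$. Hence there are only finitely many $\Sigma$, and the components of $\cC_{[\ell]}$ are among the lines $\bP(T_{[\ell]}\Sigma^*)$.
\end{proof}

\end{document}
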